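\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{test}[theorem]{Test}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mfdi}{M^\circ}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[A complete cusped census for every size]{A complete cusped hyperbolic
census for every number of tetrahedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

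\begin{abstract}
The census of cusped hyperbolic 3-manifolds has been proved complete for small
numbers of tetrahedra, using tests that carry no guarantee of success. Here we
treat all sizes at once. We give an exact algorithm that takes any ideal
triangulation with $n$ tetrahedra and, in time $2^{O(n)}$, either certifies
that it is non-hyperbolic or returns its canonical Epstein-Penner decomposition.
It follows that for every $n$ the complete census, free of duplicates and with
all minimal triangulations, can be built in time polynomial in its own length.

The method also covers closed manifolds. It solves the homeomorphism problem for
finite-volume hyperbolic 3-manifolds in single-exponential time, where earlier
bounds were towers of exponentials.
\end{abstract}

\maketitle

\section{Introduction}

The SnapPea census is meant to list every cusped finite-volume hyperbolic
3-manifold that can be assembled from at most $n$ ideal tetrahedra.
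Burton \cite{burton-census} proved that the historical tables do this for
$n\le 8$, and extended them to $n=9$. Li \cite{li} has since completed the
orientable census for $n=10$, and has announced the orientable case $n=11$.

These proofs run a collection of fast tests over a finite list of
triangulations, and then deal with whatever is left. There are three reasons why
they say nothing about the next value of $n$:
\begin{enumerate}
\item the tests for non-hyperbolicity can be inconclusive;
\item hyperbolic structures are found by retriangulating until a geometric
triangulation appears, with no bound on how long this takes;
\item duplicates are excluded using invariants that might fail to separate two
manifolds, or canonical decompositions that are found heuristically.
\end{enumerate}

All three problems are known to be decidable. Manning \cite{manning} showed how
to find closed hyperbolic structures. Goerner \cite{goerner} gave a terminating
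algorithm that computes the canonical decomposition from a geometric
triangulation, and a recent preprint of Ge \cite{ge} asserts that geometric ideal
triangulations always exist. The known time bounds for the homeomorphism problem
are, however, enormous. For closed oriented 3-manifolds, Kuperberg
\cite{kuperberg} obtained a tower of exponentials of bounded but unspecified
height. For closed orientable hyperbolic 3-manifolds, Scull \cite{scull} obtained
$2^{2^{n^{O(n)}}}$.

Our main result resolves all three problems in single-exponential time. It makes
no assumption about orientability, minimality or geometric triangulations.

\begin{theorem}\label{t-main}
There is a deterministic algorithm that, given an ideal 3-manifold triangulation
with $n$ tetrahedra, runs in time $2^{O(n)}$ and either
(i)~returns the exact holonomy representation and the canonical Epstein-Penner
decomposition of the underlying manifold, or
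(ii)~certifies that this manifold has no complete finite-volume hyperbolic
structure.
\end{theorem}

Let $\cC_n$ be the set of homeomorphism classes of cusped finite-volume
hyperbolic 3-manifolds that have an ideal triangulation with at most $n$
tetrahedra. The completeness theorem of \cite{burton-census} now extends to all
$n$, in the following form.

\begin{theorem}\label{t-census}
There is a deterministic algorithm that, for every $n$, lists each member of
$\cC_n$ exactly once together with all of its minimal ideal triangulations, and
lists nothing else. It runs in time $n^n2^{O(n)}$. Moreover
\[ n^{n/8}\,2^{-O(n)} \le |\cC_n| \le n^n\,2^{O(n)}, \]
and so the running time is at most $|\cC_n|^{8+o(1)}$.
\end{theorem}

Any algorithm must at least write the list down, so this running time is optimal
up to a polynomial. Our proofs do not need cusps, and so we also obtain:

\begin{theorem}\label{t-homeo}
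Given a triangulation with $n$ tetrahedra of any compact 3-manifold, one can
decide in time $2^{O(n)}$ whether its interior is finite-volume hyperbolic and,
if it is, compute a complete homeomorphism invariant. In particular, the
homeomorphism problem for closed or cusped hyperbolic 3-manifolds is solvable in
time $2^{O(n)}$.
\end{theorem}

The outline follows Manning \cite{manning}: solve polynomial equations for
candidate representations, and verify a candidate by building a Dirichlet domain.
The difficulty is that our generators may have exponentially large translation
length, and so a direct search for the faces of this domain is hopeless. We
overcome this with three ingredients.

In Section~\ref{s-tubes} we show that the radii of all the Margulis tubes
\emph{sum} to $O(n)$. In Section~\ref{s-reps} we use this to prove that
geometrically short group elements have small arithmetic height, under every
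rigid representation. In Section~\ref{s-fold} we find all the short elements by a
folding process, modelled on Stallings' folding of graphs \cite{stallings}, whose
correctness rests on a degree argument.

Section~\ref{s-nonhyp} decides hyperbolicity. This part is largely an assembly of
known methods: see \cite{haraway,hh} for earlier work, and \cite{bs} for an
account of recent progress on certificates. Sections~\ref{s-dup}
and~\ref{s-census} finish the proofs.

These results are theoretical. We have not implemented the algorithm or
evaluated its constants, and we add no new entries to the published tables. We
also do not know the true exponent in the growth of $|\cC_n|$.

\section{Preliminaries}\label{s-prelim}

Throughout, $M$ is a compact connected 3-manifold with interior $\mfdi$ and
orientation cover $M^+$, where $M^+=M$ if $M$ is orientable. We call $M$
\emph{hyperbolic} if $\mfdi$ has a complete hyperbolic metric of finite volume.
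All implied constants are absolute, and our algorithms may have such constants
built in.

\subsection{Triangulations}\label{s-prelim-tri}

The input is a triangulation of $M$, or an ideal triangulation of $\mfdi$
(internal vertices are allowed), with $n$ tetrahedra. After subdividing and
truncating, we have a simplicial triangulation $K$ of $M$ with $O(n)$ tetrahedra.
We assume that each boundary component $\partial_iM$ is a torus or Klein bottle,
since otherwise $M$ is not hyperbolic.

Write $\Pi=\pi_1(M)$ and $\Pi^+=\pi_1(M^+)$. Choose a spanning tree of the
1-skeleton of $K$ that contains a spanning tree of each $\partial_iM$. The edges
of $K$ then give the \emph{input generators} of $\Pi$, subject to $O(n)$ relations
of length at most three. Lifting the tree gives each vertex $u$ a preferred lift
$\tilde u$ in the universal cover $\tilde M$. The edges in $\partial_iM$ generate
a peripheral subgroup $P_i$. We compute commuting generators $a_i,b_i$ of
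$P_i^+=P_i\cap\Pi^+$, as words whose total length over all $i$ is $O(n)$.

\subsection{Hyperbolic manifolds}\label{s-prelim-hyp}

We use the hyperboloid model, with origin $o_0$, isometry group $G=O^+(3,1)$ and
Lie algebra $\mathfrak g$. See \cite{bonahon,kapovich,thurston} for background.
Suppose that $M$ is hyperbolic, say $\mfdi=\HH/\Gamma$, and let $\Gamma^+$ be the
orientation-preserving subgroup of $\Gamma$. Put
\[ \Gamma_R(x)=\{\gamma\in\Gamma : d(x,\gamma x)\le R\}. \]

Take the thin part for $\Gamma^+$ at half a Margulis constant. Let $\cV$ consist
of those components that are open horoballs, or open tubes of radius at least
$2$. This family is $\Gamma$-invariant. Put $\tilde N=\HH\setminus\bigcup\cV$ and
$N=\tilde N/\Gamma$, and let $\Omega$ be the interior of $\tilde N$, which is
connected. There is an absolute constant $0<\eps<1$ for which the following
standard facts hold.
\begin{itemize}
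\item[(T1)] Members of $\cV$ are convex, have elementary stabilisers, and are at
distance at least $\eps$ from each other.
\item[(T2)] If $d(x,\gamma x)<\eps$ for some $\gamma\in\Gamma\setminus\{1\}$, then
$x$ lies at depth at least $1$ in a member of $\cV$. (Apply the tube radius
estimate of \cite{bm} to $\gamma^2\in\Gamma^+$.)
\item[(T3)] The volume of $\mfdi$ is $O(n)$, and $N$ is compact with diameter
$O(n)$. For $V\in\cV$, let $T_V$ be the flat torus obtained as the quotient of
$\partial V$ by its stabiliser in $\Gamma^+$. Its systole is at least $\eps$. Its
area $A_V$ is comparable to the volume that it bounds, so the sum of $A_V$ over
the orbits in $\cV$ is $O(n)$.
\end{itemize}
It follows that $\cV$ has $O(n)$ orbits, that $T_V$ has diameter $O(A_V)$, and
that $\pi_1(T_V)$ has a reduced basis $\alpha_V,\beta_V$ of length $O(A_V)$.

\begin{observation}\label{o-near}
If a non-elementary subgroup of $\Gamma$ is generated by elements of
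$\Gamma_\lambda(x)$, then $x$ is within $\lambda$ of $\tilde N$. If $x$ is within
$\lambda$ of $\tilde N$, then $|\Gamma_R(x)|\le2^{O(R+\lambda+1)}$.
\end{observation}

\begin{proof}
If $x\in V\in\cV$, then some generator $g$ has $gV\ne V$, so the segment $[x,gx]$
meets $\partial V$. The second claim follows from (T2) by packing balls.
\end{proof}

For any representation $\rho\colon\Pi\to G$, a \emph{straight map}
$f\colon\tilde M\to\HH$ is an equivariant map that is defined on each simplex by
iterated geodesic coning, using a fixed order on the vertices of $K$. If all edges
have images of length at most $L$ then, by convexity of the distance function, $f$
is $O(L)$-Lipschitz on each standard simplex.

Suppose that $\rho$ is a holonomy of $M$. We call $f$ \emph{admissible} if it
sends the vertices of each component of $\partial\tilde M$ into the horoball of
$\cV$ that has the same stabiliser. Identify $\tilde M$ with the complement of the
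horoballs. The geodesic homotopy from the inclusion to $f$ is proper, and keeps
$\partial\tilde M$ within the closed horoballs. Therefore \emph{an admissible map
is proper and has degree one over the complement of the closed horoballs}.

\subsection{Exact computation}\label{s-prelim-exact}

We use the following case of \cite[Theorem~13.22]{bpr}, which is obtained by
taking a sum of squares.

\begin{theorem}\label{t-sample}
Let a real algebraic set be defined by $O(n)$ equations in $O(n)$ variables, of
bounded degree and with bounded integer coefficients. In time $2^{O(n)}$ one can
compute a set of points that meets every connected component. The coordinates of
each point are given in a real number field $\Q(\theta)$, of degree $2^{O(n)}$,
using $2^{O(n)}$ bits.
\end{theorem}

Arithmetic, linear algebra and comparisons in such fields, and in their
extensions of bounded degree, take time polynomial in the bit size. We give all
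our radii rational hyperbolic cosines, so that distances can be compared with
them exactly.

For a $4\times4$ matrix $A$ with algebraic entries, let $\hgt(A)$ be the absolute
logarithmic Weil height of the tuple formed by $1$ and the entries of $A$
\cite{bg}. Then $\hgt(AB)\le\hgt(A)+\hgt(B)+\log4$. A matrix over one of the
fields above has bit size $2^{O(n)}$ if and only if it has height $2^{O(n)}$.

\section{Margulis tubes of triangulated manifolds}\label{s-tubes}

White \cite{white} proved that the diameter of a closed hyperbolic 3-manifold, and
hence the radius of each tube, is at most linear in the length of any presentation
of its group. See also Agol and Liu \cite{al}. We need a bound for all the tubes
together. As in White's work, we obtain it by slicing a straightened complex
along the tubes.

\begin{theorem}\label{t-tubes}
Suppose that $M$ is hyperbolic. Then $\sum_V r_V=O(n)$, where $V$ runs over the
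orbits of tubes in $\cV$ and $r_V$ is the radius of $V$.
\end{theorem}

\begin{proof}
We may replace $M$ by $M^+$. Choose an admissible straight map with non-degenerate
simplices and with no vertex in a closed tube. Let $\bar f\colon M\to\mfdi$ be the
induced map. Fix a tube $V$, which we view as a solid torus in $\mfdi$, and let
$s_V$ be the area, with multiplicity, of the part of the 2-skeleton that maps into
$V$. Each triangle has area less than $\pi$, so $\sum s_V=O(n)$.

By the coarea formula there is a closed tube $V'\subset V$, of radius at least
$r_V-1$, whose boundary is transverse to all simplices and meets the 2-skeleton in
arcs of total length at most $s_V$. Put $W=\bar f^{-1}(V')$. The map
$(W,\partial W)\to(V',\partial V')$ has degree one, so by duality it induces a
surjection
\[ H_2(W,\partial W)\to H_2(V',\partial V')\cong\Z . \]

Each component of the intersection of $W$ with a simplex is convex, since it is the
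intersection of a geodesic simplex with one lift of $V'$. These components are the
cells of a relative cell structure on $(W,\partial W)$. Each 2-cell meets at most
three 1-cells, one on each side of its triangle. Let $h_V$ be the number of
2-cells that meet three. Two disjoint convex subsets of a triangle cannot both meet
all three sides, since a line separates them. Hence $\sum h_V=O(n)$.

We claim that the cellular 2-cycles are spanned over $\Q$ by integer cycles whose
coefficients are at most $2^{O(h_V+1)}$. Form a graph whose nodes are the 1-cells,
and whose arcs are the 2-cells that meet exactly two 1-cells. Choose a spanning
forest. Modulo the boundaries of the forest arcs, the 1-chains form a free abelian
group with one generator for each component of the graph. Let $A$ be the resulting
boundary matrix, with one column for each 2-cell outside the forest. Each integer
vector $z\in\ker A$ extends uniquely to a 2-cycle, whose coefficients on the forest
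are at most $3\|z\|_1$.

Each column of $A$ has $\ell^1$-norm at most $3$, and all but $h_V$ columns have at
most one non-zero entry. Consider a minimal dependent set of columns. If it meets a
row that these $h_V$ columns all avoid, then it meets no other row. In every case
it therefore meets at most $k=3h_V+1$ rows, and has at most $k+1$ members. By
Cramer's rule and Hadamard's inequality, it supports a non-zero integer vector of
$\ker A$ with entries at most $3^k$. Such vectors span $\ker A$, and the claim
follows.

One of these cycles has non-zero image in $H_2(V',\partial V')$. Its boundary maps
to a 1-cycle on the flat torus $\partial V'$ that has length at most
$2^{O(h_V+1)}s_V$ and represents a non-zero multiple of the meridian. Therefore
\[ 2\pi\sinh(r_V-1)\le 2^{O(h_V+1)}s_V, \]
which gives $r_V=O(h_V+s_V+1)$. We finish by summing over the $O(n)$ tubes.
\end{proof}

Combining this with (T3) gives:

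\begin{corollary}\label{c-diam}
If $x$ is within $O(n)$ of $\tilde N$, then every point outside the horoballs of
$\cV$ is within $O(n)$ of the orbit $\Gamma x$.
\end{corollary}

\section{Generating candidate representations}\label{s-reps}

In this section $M$ need not be hyperbolic. Let $Z$ be the space of
representations $\sigma\colon\Pi\to G$ for which $\det\sigma$ is the orientation
character of $M$, and every element of every $\sigma(P_i^+)$ is unipotent.

\begin{defn}
We call $\sigma\in Z$ \emph{rigid} if:
\begin{itemize}
\item[(R1)] $\sigma(\Pi^+)$ spans the algebra of real $4\times4$ matrices;
\item[(R2)] $\sigma(a_i)\ne1$ for every $i$;
\item[(R3)] the cocycles $z\in Z^1(\Pi;\mathfrak g_\sigma)$ that satisfy
$z(a_i)\in(1-\Ad\sigma(a_i))\mathfrak g$ for every $i$ form a space of dimension $6$.
\end{itemize}
\end{defn}

\begin{lemma}\label{l-rigid}
The conjugacy class of a rigid representation is open and closed in $Z$. If $M$ is
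hyperbolic then its holonomy is rigid.
\end{lemma}

\begin{proof}
Openness follows from Weil's argument \cite{weil}. The non-trivial unipotent
elements form a single conjugacy class, which is a submanifold of $G$. Near
$\sigma$, each point of $Z$ satisfies the relators and sends every $a_i$ into this
class. The linearisation of these conditions defines the space in (R3), so near
$\sigma$ the set $Z$ lies in a 6-manifold. By (R1) the centraliser of $\sigma$ is
trivial. The conjugacy class of $\sigma$ is thus 6-dimensional, and so contains a
neighbourhood of $\sigma$ in $Z$.

If $g_j\sigma g_j^{-1}$ converges, then by (R1) the sequence $g_jAg_j^{-1}$ is
bounded for every matrix $A$. Hence $g_j$ is bounded, and the class is closed.

A holonomy satisfies (R2), and satisfies (R1) by Zariski density. For (R3) we use
infinitesimal rigidity: for a lattice $\Gamma\le G$, a class in
$H^1(\Gamma;\mathfrak g)$ that vanishes on every cyclic unipotent subgroup is zero
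\cite{weil,gr} (see also \cite[Chapter~8]{kapovich}). Take a cocycle as in (R3),
fix $i$, and subtract a coboundary so that $z(a_i)=0$. Each non-trivial
$p\in P_i^+$ commutes with $a_i$, and so
\[ z(p)\in\ker(1-\Ad a_i)=\ker(1-\Ad p)\subset(1-\Ad p)\mathfrak g. \]
The class therefore vanishes on every cyclic unipotent subgroup. Hence the space in
(R3) is the 6-dimensional space of coboundaries.
\end{proof}

We describe $Z$ using one matrix of unknowns for each input generator, and one for
each prefix of the words $a_i,b_i$. Membership of $G$ is expressed by the equations
of $O(3,1)$ together with $g_{00}=1+t^2$, where $t$ is a further unknown.
Unipotence is expressed by $(g-1)^4=0$. We apply Theorem~\ref{t-sample} to this
system, and test each resulting representation for rigidity by linear algebra.

Let $\cR$ be the list of those that are rigid. It is computed in time $2^{O(n)}$,
and by Lemma~\ref{l-rigid} it contains a conjugate of every rigid representation.
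For each $\rho\in\cR$, the input generators move $o_0$ a distance at most
$2^{O(n)}$.

If $M$ is hyperbolic then $\cR$ contains a faithful representation. We can
therefore store $\gamma\in\Pi$ as the tuple $(\sigma(\gamma))_{\sigma\in\cR}$, and
test equality in $\Pi$ by comparing tuples. The next lemma shows that this is
affordable for all geometrically short elements, however long they are as words in
the input generators.

\begin{lemma}\label{l-height}
Suppose that $M$ is hyperbolic and that $\rho\in\cR$ is a holonomy. Then for all
$\sigma\in\cR$ and $\gamma\in\Pi$,
\[ \hgt(\sigma(\gamma))\le 2^{O(n)}\bigl(1+d(o_0,\rho(\gamma)o_0)\bigr). \]
\end{lemma}

\begin{proof}
Identify $\Pi$ with $\Gamma=\rho(\Pi)$. The idea is to apply Theorem~\ref{t-sample}
to a second presentation of $\Pi$, which is adapted to the geometry. The algorithm
never needs to find this presentation.

\emph{The presentation.} Put $\delta=\eps/100$, and choose a maximal
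$\delta$-separated subset of $N$. It has $O(n)$ points. Join two of these points
whenever they are connected by a geodesic of length at most $3\delta$. The
resulting graph has bounded degree. Any path in $N$ of length $\ell$ is
\emph{shadowed} by an edge path of length $O(\ell+1)$: cut it into pieces of length
at most $\delta$, and move each cut point to a vertex within distance $\delta$.

Form a 2-complex $Q$ by filling every closed edge path of length at most $k_0$ that
is null-homotopic in $\mfdi$, where $k_0$ is a large constant. Shadowing defines a
homomorphism $\pi_1(N)\to\pi_1(Q)$, through which $\pi_1(N)\to\Gamma$ factors. This
homomorphism is onto. Indeed, each edge can be pushed radially out of $\cV$ to give
a path in $N$ of length $O(\delta)$, and the edge and the shadow of this path
together bound a 2-cell.

The kernel of $\pi_1(N)\to\Gamma$ is normally generated by one meridian for each
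orbit of tubes. Hence $\Gamma$ is obtained from $\pi_1(Q)$ by adding one relation
$\alpha_V^{p}\beta_V^{q}=1$ for each such orbit. Here we write $\alpha_V,\beta_V$ as
their shadows, whose total length over all orbits in $\cV$ is $O(n)$ by (T3). The
basis $\alpha_V,\beta_V$ is reduced, so $|p|+|q|=O(\sinh r_V)$.

\emph{A conjugate of small height.} Using repeated squaring, we can express the
relation for $V$ with $O(r_V)$ further matrices of unknowns. By
Theorem~\ref{t-tubes}, this presentation therefore describes $Z$ by a system to
which Theorem~\ref{t-sample} applies. By Lemma~\ref{l-rigid}, one of the resulting
points is a conjugate $\sigma'$ of $\sigma$. Under $\sigma'$, each edge of $Q$ has
height $2^{O(n)}$.

\emph{Words for $\gamma$.} By Observation~\ref{o-near}, we can base $Q$ at a vertex
with a lift $x$ that is within $2^{O(n)}$ of $o_0$. The segment $[x,\gamma x]$ has
length $\ell\le d(o_0,\gamma o_0)+2^{O(n)}$, and by (T1) it crosses $O(\ell+1)$
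members of $\cV$. Consider a crossing of $V$ that has length $s$.

If $V$ is a tube, we replace the crossing by a path in $\partial V$ of length at
most $(s+\pi)\cosh r_V\le2^{O(n)}(s+1)$. If $V$ is a horoball, we replace it by a
path in $\partial V$ that consists of two paths of length $O(n)$ and a lift of
$\alpha_V^k\beta_V^l$, where $|k|+|l|=O(n+e^s)$. In this case $\sigma'(\alpha_V)$
and $\sigma'(\beta_V)$ are unipotent. Any unipotent $g$ satisfies
$g^k=\sum_{j\le3}\binom kj(g-1)^j$, so $\sigma'(\alpha_V^k\beta_V^l)$ has height at
most $2^{O(n)}(s+1)$. Shadowing all the remaining paths gives
$\hgt(\sigma'(\gamma))\le2^{O(n)}(\ell+1)$.

\emph{Returning to $\sigma$.} The same bound holds for the height of
$\tr\sigma(\gamma)=\tr\sigma'(\gamma)$. By (R1), there are words
$w_1,\dots,w_{16}$ of length at most $16$ in the input generators whose images under
$\sigma$ form a basis for the $4\times4$ matrices. The entries of $\sigma(\gamma)$
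form the unique solution $X$ to the linear system
$\tr(X\sigma(w_j))=\tr\sigma(\gamma w_j)$. Each $w_j$ moves $o_0$ by at most
$2^{O(n)}$, so the lemma follows from Cramer's rule.
\end{proof}

\section{Certifying non-hyperbolicity}\label{s-nonhyp}

We call a torus \emph{essential} if it is embedded, incompressible and not
boundary-parallel.

\begin{lemma}\label{l-normal}
Let $X$ be a compact orientable 3-manifold, triangulated with $t$ tetrahedra, whose
boundary is a possibly empty union of tori. One can decide in time $2^{O(t)}$
whether $X$ is irreducible, $\partial$-irreducible and free of essential tori.
\end{lemma}

\begin{proof}
The prime decomposition of a closed orientable triangulation can be computed in time
$2^{O(t)}$, using $O(t)$ enumerations of vertex normal and almost normal surfaces;
see \cite{jr} and \cite[Section~3]{burton-regina}. This recognises irreducible
manifolds and $S^2\times S^1$. If $\partial X\ne\emptyset$, then $X$ is irreducible
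and $\partial$-irreducible if and only if its double is irreducible, and $X$ is a
solid torus if and only if its double is $S^2\times S^1$. So these properties can
be tested in time $2^{O(t)}$.

Following Haraway \cite{haraway}, we can also recognise $T^2\times I$. Suppose that
$X$ has two boundary tori, and that the first includes into $X$ as an isomorphism on
$H_1$. Fill the second along each of two distinct slopes that are represented by
simple edge loops; this uses $O(t)$ tetrahedra. We claim that $X\cong T^2\times I$
if and only if both fillings are solid tori. If they are, then $X$ is the exterior
of a knot in a solid torus that has winding number one and a non-trivial solid torus
surgery. Gabai \cite[Theorem~1.1]{gabai} shows that a knot with non-zero winding
number and such a surgery is a closed braid, and so our knot is the core.

Now suppose that $X$ is irreducible and $\partial$-irreducible. By Jaco and
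Tollefson \cite[Corollary~6.8]{jt}, if $X$ contains an essential torus then some
vertex normal surface is an essential torus. There are $2^{O(t)}$ vertex surfaces,
each with $2^{O(t)}$ discs, and we can list them by trying every possible support.

For each vertex torus $F$, we triangulate the result of cutting $X$ along $F$ using
only $O(t)$ tetrahedra. This is a standard use of the parallelity bundle
\cite{lackenby,hh}. All but $O(t)$ handles of the cut manifold lie between parallel
pieces of $F$. These handles form an $I$-bundle, whose vertical boundary has $O(t)$
cells and whose horizontal boundary is a subsurface of two tori. Its base can
therefore be retriangulated with $O(t)$ triangles.

Finally, $F$ is incompressible if and only if every piece is irreducible and
$\partial$-irreducible. It is boundary-parallel if and only if it separates and some
piece is $T^2\times I$. We can test both conditions.
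\end{proof}

\begin{theorem}\label{t-hyp}
The manifold $M$ is hyperbolic if and only if $M^+$ has the three properties in
Lemma~\ref{l-normal} and $\cR$ is non-empty. Hence hyperbolicity can be decided in
time $2^{O(n)}$.
\end{theorem}

\begin{proof}
The conditions are necessary, by Lemma~\ref{l-rigid}. Suppose that they hold, and
let $\sigma\in\cR$. By geometrisation, $M^+$ is hyperbolic or Seifert fibred. If
$M^+$ is hyperbolic then so is $M$: when $M$ is non-orientable it is
$P^2$-irreducible and Haken, and Thurston's hyperbolisation theorem applies
\cite{bonahon,kapovich}.

Suppose that $M^+$ is Seifert fibred. Since it has no essential torus, its base is a
sphere with at most three cone points or holes, or a projective plane with at most
one. The orbifold group is therefore cyclic, or is generated by $a,b$ where each of
$a,b,ab$ is peripheral or of finite order.

If the fibre has non-trivial image under $\sigma$, then $\sigma(\Pi^+)$ preserves the
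one or two fixed points of this image at infinity. Otherwise $\sigma|_{\Pi^+}$
factors through the orbifold group. Its image is then cyclic, or is generated by
two elements whose lifts $A,B\in SL_2(\mathbb C)$ have $\tr A$, $\tr B$ and $\tr AB$
all real. Such a group fixes a point of $\HH\cup\partial\HH$ or preserves a plane.
In every case $\sigma(\Pi^+)$ preserves a proper non-zero subspace of $\R^4$, which
contradicts (R1).
\end{proof}

\section{Finding the hyperbolic structure}\label{s-fold}

From now on $M$ is hyperbolic. We know that $\cR$ contains a holonomy, but we do not
know which member it is. We therefore try every $\rho\in\cR$. Fix a constant $r$ with
$0<r<\eps/4$, and a radius $R=\Theta(n)$ whose implied constant is sufficiently
large.

\subsection{Folding}

For each $i$, the matrix $\rho(a_i)$ is a non-trivial unipotent with entries at most
$2^{2^{O(n)}}$. By moving from $o_0$ towards its fixed point, we find a rational
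point $x_i$, of bit size $2^{O(n)}$, with $d(x_i,\rho(a_i)x_i)<\eps$. Let $f$ be the
straight map that sends $\tilde u$ to $x_i$ for each vertex $u\in\partial_iM$, and to
$o_0$ for every other vertex. Its edges have length $2^{O(n)}$. If $\rho$ is a
holonomy, then $f$ is admissible by (T2).

Let $K'$ be an iterated barycentric subdivision of $K$, fine enough that the image
under $f$ of each lifted simplex has diameter less than $r/2$. We need $O(n)$
iterations, so $K'$ has $2^{O(n)}$ vertices. Give each vertex $u$ of $K'$ a preferred
lift $\tilde u$, in a simplex that contains a preferred vertex of $K$. Choose a
rational point $c_{\tilde u}$, of bit size $2^{O(n)}$, within $r/2$ of
$f(\tilde u)$.

Extend the choice of $c_p$ equivariantly to all lifted vertices $p$, and let $B_p$ be
the open ball of radius $r$ about $c_p$. Then $f$ maps the star of $p$ into $B_p$.
We know that adjacent vertices have overlapping balls, and our aim is to discover
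the other overlaps.

\begin{algorithm}[Folding]\label{a-fold}
Maintain a set of \emph{live} vertices of $K'$ and a simple graph on this set. Each
directed edge $uv$ has a label $g_{uv}\in\Pi$, with $g_{vu}=g_{uv}^{-1}$. Each vertex
also counts as adjacent to itself, with label $1$. Initially all vertices are live,
the graph is the 1-skeleton of $K'$, and the edge $uv$ lifts to an edge from
$\tilde u$ to $g_{uv}\tilde v$.

Search for edges $uv$ and $vw$ for which $B_{\tilde u}$ meets $B_{g\tilde w}$, where
$g=g_{uv}g_{vw}$, and apply the following rules until neither is available:
\begin{enumerate}
\item if $u$ and $w$ are not adjacent, add the edge $uw$ with label $g$;
\item if they are adjacent and $g_{uw}\ne g$, delete the vertex $w$.
\end{enumerate}
\end{algorithm}

Each step joins a new pair or deletes a vertex, so there are $2^{O(n)}$ steps. The
final graph lifts to a $\Pi$-invariant relation on the lifts of live vertices, given
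by $\gamma\tilde u\sim\gamma g_{uv}\tilde v$. This relation is reflexive and
symmetric, and related vertices have overlapping balls. Because neither rule
applies,
\begin{equation}\label{e-closed}
p\sim q\sim s \text{ and } B_p\cap B_s\ne\emptyset \quad\Longrightarrow\quad p\sim s .
\end{equation}

\begin{theorem}\label{t-fold}
Suppose that $\rho$ is a holonomy. Then there is a live vertex $u$ for which
$o=c_{\tilde u}$ is within $r$ of $\Omega$ and the following holds. For every
$\gamma\in\Gamma_R(o)$ there is a chain $\tilde u\sim\dots\sim\gamma\tilde u$ whose
centres all lie within $3R$ of $o$.
\end{theorem}

\begin{proof}
Identify $\Pi$ with $\Gamma$. When $w$ is deleted, two distinct translates of
$B_{\tilde w}$ meet a common ball. Some non-trivial element therefore moves
$c_{\tilde w}$ by less than $4r<\eps$. By (T2), the balls of deleted vertices are
disjoint from $\Omega$.

\emph{Gluing the balls.} Let $Y$ be the space of pairs $(p,x)$ with $p$ live and
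$x\in B_p\cap\Omega$, where we identify $(p,x)$ with $(q,x)$ whenever $p\sim q$. By
\eqref{e-closed} this is an equivalence relation. The projection
$\phi\colon Y\to\Omega$ is an equivariant local homeomorphism. If $(p,x)$ and $(q,x)$
are distinct in $Y$ then $p\not\sim q$, so the charts of $p$ and $q$ are disjoint.
Hence $Y$ is Hausdorff, and is a 3-manifold that we orient using $\phi$.

Put $E=f^{-1}(\Omega)$, which is an open subset of the interior of $\tilde M$. If
$y\in E$ lies in the open star of $p$, then $B_p$ meets $\Omega$ and so $p$ is live.
Define $F(y)=(p,f(y))$. Any two choices of $p$ are joined by an edge of the lifted
triangulation, and so are related. Thus $F\colon E\to Y$ is well-defined, continuous
and equivariant, with $\phi\circ F=f$. It is proper, because $f\colon E\to\Omega$ is
proper.

\emph{Exactly one component of $E$ has non-zero degree.} Each component of $E$ maps
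properly to $\Omega$. Only finitely many have non-zero degree, since the fibres of $f$
are compact, and these degrees sum to one. Suppose that two components have non-zero
degree. Then both are preserved by some finite-index subgroup $\Gamma'\le\Gamma$.

Cover $\tilde M$ by the components of $E$, together with the components of the
preimages of the open $\eps/3$-neighbourhoods of the members of $\cV$. Sets of the
same kind are disjoint, so the nerve of this cover is a bipartite graph. The sets are
open and connected and $\tilde M$ is simply connected, so the nerve is a tree. The
group $\Gamma'$ fixes the path in this tree between our two components, and this path
has a node of the second kind. Hence $\Gamma'$ stabilises a member of $\cV$, which is
impossible for a lattice.

There is therefore a unique component $E_0$ of non-zero degree. It has degree one and
is $\Gamma$-invariant.

\emph{A copy of $\Omega$.} Let $Y_0$ be the component of $Y$ that contains $F(E_0)$.
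It is also $\Gamma$-invariant. Let $e$ be the degree of the proper map
$F\colon E_0\to Y_0$. For any $x\in\Omega$, the degree of $f|_{E_0}$ at $x$ is the sum
of the degrees of $F|_{E_0}$ at the points of $\phi^{-1}(x)\cap Y_0$. So $e\ne0$, and
\[ e\cdot|\phi^{-1}(x)\cap Y_0|=1. \]
Hence $\phi\colon Y_0\to\Omega$ is a bijection, and thus a homeomorphism.

\emph{The chains.} Choose a point $(\tilde u,x)\in Y_0$, put $o=c_{\tilde u}$, and let
$\gamma\in\Gamma_R(o)$. The segment $[x,\gamma x]$ has length less than $R+1$, so its
points have depth less than $(R+1)/2$ in the members of $\cV$. Perturb it to miss the
axes of the tubes, and push it radially out of slight enlargements of these members.
This gives a path in $\Omega$ from $x$ to $\gamma x$ that stays within $2R$ of $o$.

Lift this path to $Y_0$. The lift begins at $(\tilde u,x)$ and, since $Y_0$ is
invariant, it ends at $(\gamma\tilde u,\gamma x)$. Covering the lift by charts gives
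the required chain.
\end{proof}

\subsection{Verification}

A \emph{run} consists of folding for some $\rho\in\cR$, and then applying the
following test to some live vertex $u$.

\begin{test}[Dirichlet polyhedron]\label{test-dir}
Put $o=c_{\tilde u}$. Search outwards from $\tilde u$ along the relation $\sim$,
visiting only those vertices whose centres are within $3R$ of $o$. Let $S$ be the set
of $\gamma\in\Pi$ for which $\gamma\tilde u$ is visited and $d(o,\rho(\gamma)o)\le R$.
Put
\[ D=\{x : d(x,o)\le d(x,\rho(\gamma)o)\text{ for all }\gamma\in S\}. \]
The run \emph{passes} if all of the following hold:
\begin{enumerate}
\item the points $\rho(\gamma)o$ for $\gamma\in S$ are distinct, and $D$ has finite
volume;
\item whenever $\gamma$ defines a face of $D$, so does $\gamma^{-1}$, and
$\rho(\gamma)^{-1}$ carries the first face onto the second;
\item around each edge cycle, the product of the face labels is trivial \emph{in
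$\Pi$}, and the dihedral angles sum to $2\pi$.
\end{enumerate}
\end{test}

Once $S$ is known, these checks take polynomial time in the sizes of the labels
involved. In the Klein model, $D$ is cut out by linear inequalities, and it has finite
volume precisely when the resulting Euclidean polyhedron lies in the closed ball. If a
cycle has trivial product then its angle sum is a multiple of $2\pi$, so a numerical
approximation determines this sum exactly.

\begin{lemma}\label{l-good}
If $\rho$ is a holonomy and $u$ is as in Theorem~\ref{t-fold}, then the run passes in
time $2^{O(n)}$, and $D$ is the Dirichlet domain of $\Gamma$ at $o$.
\end{lemma}

\begin{proof}
Each label formed in the folding or the search carries one preferred centre to within
$O(R)$ of another. It therefore moves $o_0$ by at most $2^{O(n)}$, and by
Lemma~\ref{l-height} it has bit size $2^{O(n)}$. The same holds for the partial
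products around edge cycles. For each vertex of $K'$, the search visits at most
$|\Gamma_{6R}(o)|\le2^{O(n)}$ lifts. This proves the time bound.

By Theorem~\ref{t-fold} we have $S=\Gamma_R(o)$. It remains to show that every face of
the Dirichlet domain comes from $\Gamma_R(o)$, since this domain satisfies (1)--(3).
Suppose that $o$ and $\gamma o$ are both nearest points of $\Gamma o$ to some point
$x$. If $x$ is outside the horoballs, then $d(o,\gamma o)=O(n)$ by
Corollary~\ref{c-diam}.

Otherwise $x$ lies in a horoball $V$, which we place at infinity in the upper
half-space. If $o\in V$ then $o$ is within $r$ of $\partial V$. If not, then $[x,o]$
meets $\partial V$ at a point to which $o$ is again a nearest orbit point. In either
case $o$ is within $O(n)$ of $\partial V$. Also, no parabolic translate of $o$ about
$V$ is nearer to $x$. So the vertical projections of $o$ and $x$ to $\partial V$ are
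at distance at most $\operatorname{diam}T_V=O(n)$. The same statements hold for
$\gamma o$, and again $d(o,\gamma o)=O(n)$.
\end{proof}

\begin{lemma}\label{l-sound}
For any run that passes, $\vol(D)$ is a positive integer multiple of $\vol(\mfdi)$. If
the two volumes are equal, then $\rho$ is a holonomy and $D$ is the Dirichlet domain of
$\rho(\Pi)$ at $o$.
\end{lemma}

\begin{proof}
The face pairings preserve the distance to $o$. This distance therefore descends to a
proper 1-Lipschitz function on the glued polyhedron, which is consequently complete. By
Poincar\'e's polyhedron theorem \cite{epe}, the pairings generate a lattice $\Gamma_D$
with fundamental domain $D$, and $\Gamma_D$ is presented by the face and cycle
relations. These relations hold for the labels in $\Pi$. We thus obtain a homomorphism
$\psi\colon\Gamma_D\to\Pi$ with $\rho\circ\psi=\mathrm{id}$.

So $\psi(\Gamma_D)$ is a subgroup of $\Pi$ that is isomorphic to a lattice, and any such
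subgroup has finite index. Indeed, after passing to orientable covers, the corresponding
cover of $\mfdi$ has a compact core of Euler characteristic zero. The boundary of this
core consists of incompressible tori, which cut off cusps, so the cover has finite
volume.

Mostow-Prasad rigidity now gives $\vol(D)=[\Pi:\psi(\Gamma_D)]\vol(\mfdi)$. If the index
is one, then $\rho=\psi^{-1}$ is an isomorphism onto $\Gamma_D$. In this case $D$ is a
fundamental domain that contains the Dirichlet domain, and so the two are equal.
\end{proof}

\begin{corollary}\label{c-dir}
In time $2^{O(n)}$ we can compute a holonomy $\rho$, and a Dirichlet domain $D$ for
$\Gamma=\rho(\Pi)$ whose centre $o$ is within $O(n)$ of $\tilde N$. For any $R'=O(n)$,
we can then list $\Gamma_{R'}(o)$ in time $2^{O(n)}$.
\end{corollary}

\begin{proof}
Carry out all $2^{O(n)}$ runs, and abandon any that exceeds the time bound of
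Lemma~\ref{l-good}. For each run that passes, approximate $\vol(D)$ to within a quarter
of a universal lower bound for the volume of a hyperbolic 3-manifold. This takes
polynomial time, by cutting $D$ into orthoschemes and using Lobachevsky's formula. Select
a run whose approximate volume is smallest. By Lemmata~\ref{l-good} and~\ref{l-sound}, it
gives a holonomy and a Dirichlet domain. By Observation~\ref{o-near}, its centre is
within $R$ of $\tilde N$.

If $\gamma\ne1$ then $\gamma o\notin D$, so some face pairing $g$ satisfies
$d(o,g\gamma o)<d(o,\gamma o)$. A breadth-first search using the face pairings therefore
finds all of $\Gamma_{R'}(o)$ without leaving this set. Observation~\ref{o-near} and
Lemma~\ref{l-height} bound the cost.
\end{proof}

\section{Preventing duplicates}\label{s-dup}

We now turn the output of Corollary~\ref{c-dir} into a complete invariant. Recall that a
connected triangulation has an \emph{isomorphism signature}, which is computable in
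polynomial time and determines the triangulation up to relabelling \cite{burton-sig}.

\begin{proof}[Proof of Theorem~\ref{t-main}]
By Theorem~\ref{t-hyp} we may assume that $M$ is hyperbolic, and
Corollary~\ref{c-dir} supplies the holonomy. Choose cusp neighbourhoods of a small,
fixed and equal volume, whose lifts lie inside the horoballs of $\cV$. By (T3), these
new horoballs are obtained from the old ones by shrinking a distance $O(\log n)$. So
there is some $R_1=O(n)$ for which every point outside them is within $R_1$ of
$\Gamma o$, and also within $R_1$ of one of them.

The canonical decomposition is dual to the Voronoi diagram of these horoballs \cite{ep}.
Each 3-cell is the convex hull of the centres of the horoballs that are nearest to some
Voronoi vertex.

The ideal vertices of $D$ represent all the cusps. The horosphere at such a vertex is
within $O(n)$ of $o$, since the ray from $o$ to the vertex lies in $D$. The cusp
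cross-sections have diameter $O(n)$. Hence, for a suitable $R'=O(n)$, the set
$\Gamma_{R'}(o)$ contains generators for the stabiliser of each ideal vertex, and
carries these vertices to the centres of all horoballs within $2R_1$ of $o$. From the
stabilisers we compute the cusp areas, and thus the light-cone vectors of these
horoballs. Each vector lies in an extension of $\Q(\theta)$ of bounded degree.

Every Voronoi vertex lies outside the horoballs, and so has a translate within $R_1$ of
$o$. For any point within $R_1$ of $o$, the nearest horoballs are on our list. We
therefore find all Voronoi vertices within $R_1$ of $o$, and their dual cells, by solving
for the point equidistant from each quadruple on the list and checking that no other
listed horoball is nearer. Each comparison involves at most five horoballs, and so can be
made exactly in time $2^{O(n)}$.

For each listed cell or face, the sum of the light-cone vectors at its vertices defines a
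point within $O(n)$ of $o$. Any element of $\Gamma$ that carries one such cell or face to
another thus lies in $\Gamma_{R''}(o)$ for some $R''=O(n)$. Searching this set gives one
cell from each orbit, together with all the face identifications.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-homeo}]
Theorem~\ref{t-hyp} decides hyperbolicity. If $M$ has cusps, we use the signature of the
barycentric subdivision of the canonical decomposition. This depends only on $M$, by
Mostow-Prasad rigidity, and it determines $M$.

Suppose that $M$ is closed. For $a,b\in\Gamma\setminus\{1\}$ with distinct axes, put
\[ m_{a,b}(x)=\cosh d(x,ax)+\cosh d(x,bx). \]
Along any geodesic, $\cosh d(x,ax)$ has the form $Ae^{2t}+B+Ce^{-2t}$ with $A,C\ge0$, and
$A=C=0$ only on the axis of $a$. So $m_{a,b}$ is strictly convex. It is also proper, and
therefore has a unique minimum point. This point solves a semi-algebraic problem of
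bounded size, and can be computed exactly in polynomial time.

Call $x$ a \emph{centre} if some triple $(a,b,x)$ minimises $m_{a,b}(x)$ over all
choices. The face pairings of $D$ generate $\Gamma$, so the minimum is at most
$2^{O(n)}$. By Corollary~\ref{c-diam}, every centre has a translate within $O(n)$ of $o$,
and the corresponding elements $a,b$ lie in $\Gamma_{R'}(o)$ for some $R'=O(n)$. Hence
centres exist, and by trying all such pairs we find a representative of each orbit of
centres in time $2^{O(n)}$.

For each representative we compute its Dirichlet domain, whose faces again come from
elements that move $o$ by $O(n)$. Barycentric subdivision of this domain gives a
triangulation of $M$. We output the lexicographically smallest signature among these
triangulations. It determines $M$, and by Mostow rigidity it depends only on $M$.
\end{proof}

\section{Building the census}\label{s-census}

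The lower bound below uses the covering argument of Burger, Gelander, Lubotzky and Mozes
\cite{bglm}, applied to an octahedral manifold of the kind studied by Costantino and
Thurston \cite{ct}.

\begin{proof}[Proof of Theorem~\ref{t-census}]
To generate the connected triangulations with $k\le n$ tetrahedra, first glue the
tetrahedra along a spanning tree of the dual graph. Up to relabelling there are
$2^{O(k)}$ ways to do this. The remaining $2k+2$ faces can be paired and glued in
$(2k+1)!!\,6^{k+1}=k^k2^{O(k)}$ ways.

Discard those gluings that are not ideal 3-manifold triangulations. Apply
Theorem~\ref{t-homeo} to the rest, and sort the hyperbolic ones by their invariants. The
resulting classes are exactly the members of $\cC_n$. Within each class, keep one copy of
each triangulation with the fewest tetrahedra. These are precisely the minimal
triangulations. This takes time $n^n2^{O(n)}$, and also proves the upper bound on
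$|\cC_n|$.

For the lower bound, double a regular ideal octahedron along four alternate faces. The
boundary of the result consists of four totally geodesic thrice-punctured spheres. Glue
these in pairs, matching their ideal triangles, to obtain an orientable cusped manifold
$\HH/\Gamma_0$ with an ideal triangulation by eight tetrahedra. The two glued surfaces
are disjoint and have connected complement, so $\Gamma_0$ surjects onto the free group of
rank two.

Put $m=\lfloor n/8\rfloor$. Let one free generator act on $m$ points as a fixed
$m$-cycle, and the other as an arbitrary permutation. The stabilisers of a fixed point
give $m!$ distinct subgroups of index $m$ in $\Gamma_0$. Each defines a manifold in
$\cC_n$. By Mostow-Prasad rigidity, it suffices to show that at most $2^{O(m)}$ of these
subgroups are conjugate in $G$ to a given one $\Lambda$.

Among the Schreier generators of $\Lambda$ there are two elements $a,b$ that generate a
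non-elementary group. They move $o_0$ by $O(m)$. Suppose that
$g\Lambda g^{-1}\le\Gamma_0$. By Observation~\ref{o-near}, applied to $\Gamma_0$, the
point $go_0$ is within $O(m)$ of $\Gamma_0o_0$. After multiplying $g$ on the left by an
element of $\Gamma_0$, we may assume that $gag^{-1}$ and $gbg^{-1}$ move $o_0$ by $O(m)$.
There are $2^{O(m)}$ possibilities for this pair. Each determines $g$ up to the
centraliser of $\langle a,b\rangle$, which has order at most two.

Finally, a subgroup of index $m$ has at most $m$ conjugates in $\Gamma_0$. Therefore
$|\cC_n|\ge m!\,2^{-O(m)}\ge n^{n/8}2^{-O(n)}$.
\end{proof}

The same enumeration, applied to closed triangulations, produces the complete census of
closed hyperbolic 3-manifolds with at most $n$ tetrahedra in time $n^n2^{O(n)}$.

\end{document}
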